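# Intermittency on an exclusion catalyst: size, motion and shape of the peaks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the peaks that carry the moments of the solution of the parabolic Anderson equation $\partial u/\partial t=\kappa\Delta u+\xi u$ on $\mathbb Z^d$, $d\ge3$, when the catalyst $\xi$ is simple symmetric exclusion in equilibrium. We show that the $p$-th moment is intermittent if and only if the $p$-point function decays exponentially, uniformly in time. The moment is then carried by islands of bounded size, whose centers are at distance at least $t$ from each other.

In $d=3$ this holds for every $\kappa>0$ and $p\ge2$, and we also describe a peak at typical times of its history. It moves by at most $\tau^{1/4+o(1)}$ in time $\tau$. It is surrounded by a Coulomb cloud of catalyst, whose charge we identify exactly. As $\kappa\to\infty$, its shape on scale $\kappa$ converges to the maximizer of the polaron variational problem.

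## 1 Introduction and main results

### 1.1 Model

Let $d\ge3$, $\kappa>0$ and $\rho\in(0,1)$. The object of this paper is the solution of

$$\frac{\partial u}{\partial t}=\kappa\Delta u+\xi u\quad\text{on }\mathbb Z^d\times[0,\infty),\qquad u(\cdot,0)=1, \tag{1.1}$$

where $\Delta f(x)=\sum_{y\sim x}[f(y)-f(x)]$. The *reactant* $u$ is driven by a *catalyst* $\xi$, which is the Markov process on $\Omega=\{0,1\}^{\mathbb Z^d}$ with generator

$$L=\frac1{2d}\sum_b(\Pi_b-1).$$

The sum runs over nearest-neighbor bonds, and $\Pi_b$ exchanges the states at the two ends of $b$. The catalyst starts from the Bernoulli measure $\nu$ with density $\rho$. Its law and expectation are denoted by $\mathbb P$ and $\mathbb E$.

We write $\chi=\rho(1-\rho)$, $p_t$ for the kernel of simple random walk with jump rate $1$, and $G(y)=\int_0^\infty p_t(y)\,dt$.

### 1.2 Lyapunov exponents and ancestral lines

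For $p\in\mathbb N$ and $x=(x_1,\dots,x_p)\in(\mathbb Z^d)^p$, put

$$m_t(x)=\mathbb E\prod_{j=1}^pu(x_j,t),\qquad Z_t=\mathbb E\,u(0,t)^p,\qquad \Lambda_p=p\lambda_p=\lim_{t\to\infty}\frac1t\log Z_t .$$

Hölder's inequality gives $m_t(x)\le Z_t$, and shows that $p\mapsto\Lambda_p$ is convex, with $\Lambda_0=0$. The system is *$p$-intermittent* if $\lambda_p>\lambda_{p-1}$.

We use two results of Gärtner, den Hollander and Maillard. The first [9, Section 2.2] is that the limit exists and that

$$\Lambda_p=\sup\operatorname{Sp}(H),\qquad H=L+\kappa\sum_{j=1}^p\Delta_j+\sum_{j=1}^p\eta(x_j)\quad\text{on }L^2(\nu)\otimes\ell^2((\mathbb Z^d)^p). \tag{1.2}$$

The second [10] is that, in $d=3$,

$$\lim_{\kappa\to\infty}\kappa(\lambda_p-\rho)=\tfrac16\chi G(0)+(6\chi p)^2\mathcal P_3, \tag{1.3}$$

where

$$a^2\mathcal P_3=\sup_{h\in H^1(\mathbb R^3),\ \|h\|_2=1}\Big[a\|(-\Delta)^{-1/2}h^2\|_2^2-\|\nabla h\|_2^2\Big],\qquad a>0. \tag{1.4}$$

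To look at a peak that contributes to $Z_t$, we weight the catalyst by $u(0,t)^p$ and trace $p$ reactant particles at $(0,t)$ back in time. Let $X=(X^1,\dots,X^p)$ be independent walks with generator $\kappa\Delta$, with law $\mathrm P_x$ and expectation $\mathrm E_x$. By the Feynman–Kac formula and the reversibility of $\xi$, the backward history has law

$$dP_t=\frac1{Z_t}\exp\Big[\int_0^t\sum_{j=1}^p\xi_s(X^j_s)\,ds\Big]\,d(\mathbb P\otimes\mathrm P_0).$$

Here $s$ is the time counted back from $t$. Given $\xi$, the *ancestral lines* $X^j$ are i.i.d. For a quantity $\Phi(s)$ observed around time $s$, we write

$$\langle\Phi\rangle_t=\frac1t\int_0^tE_t\,\Phi(s)\,ds,\qquad \langle\Phi\rangle=\limsup_{t\to\infty}\langle\Phi\rangle_t .$$

If $\Phi(s)$ involves a time window of fixed length, we omit the values of $s$ for which the window leaves $[0,t]$.

### 1.3 Main theorems

The first theorem concerns the field $u(\cdot,t)$ itself. Let $\Gamma_t$ be the set of sites $z$ such that $u(z,t)\ge e^{\lambda_pt}$ and $z$ maximizes $u(\cdot,t)$ over the ball of radius $t$ around $z$, ties being broken lexicographically. Distinct points of $\Gamma_t$ are more than $t$ apart.

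**Theorem 1.1 (Size).** *Let $d\ge3$, $\kappa>0$ and $p\ge2$.*

*(i) The system is $p$-intermittent if and only if there are $c,C>0$ such that, for all $t\ge0$ and all $x$,*

$$C^{-1}e^{-C(\operatorname{diam}x\,\wedge\,t)}\le\frac{m_t(x)}{Z_t}\le Ce^{-c(\operatorname{diam}x\,\wedge\,t)}. \tag{1.5}$$

*(ii) In that case $\mathbb P(0\in\Gamma_t)\le Ce^{-ct}$ and, for all $0\le R\le t$,*

$$\mathbb E\big[u(0,t)^p;\ \operatorname{dist}(0,\Gamma_t)>R\big]\le Ce^{-cR}Z_t. \tag{1.6}$$

*(iii) In $d=3$ the above holds for all $\kappa>0$ and $p\geq2$.*

By the spatial ergodic theorem, (1.6) has an almost sure reading. As the summation box grows, all but a fraction $Ce^{-cR}$ of $\sum_yu(y,t)^p$ comes from the balls of radius $R$ around $\Gamma_t$. The radius $R$ need not grow with $t$.

The second theorem describes how a peak moves and what surrounds it.

**Theorem 1.2 (Motion and cloud).** *Let $d=3$, $\kappa>0$ and $p\ge1$.*

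*(i) $\langle1\{\operatorname{diam}X_s\ge r\}\rangle\le Ce^{-cr}$ for all $r\ge0$.*

*(ii) For all $\varepsilon,N>0$ there is a $C$ such that, for all $\tau\ge1$,*

$$\big\langle1\{|X^1_{s+\tau}-X^1_s|>\tau^{1/4+\varepsilon}\}\big\rangle\le C\tau^{-N}.$$

*(iii) For all but countably many $\rho$ the derivative $\partial_\rho\lambda_p$ exists. Whenever it does, it is positive and*

$$\lim_{|y|\to\infty}\limsup_{t\to\infty}\left|\frac{\langle\xi_s(X^1_s+y)-\rho\rangle_t}{G(y)}-2p\,\rho(1-\rho)\,\partial_\rho\lambda_p\right|=0 .$$

Since $G(y)\sim3/(2\pi|y|)$, part (iii) is a Coulomb law for the excess density of the catalyst.

The third theorem identifies the shape. By Lieb [13], the problem (1.4) with $a=6\chi p$ has a unique positive maximizer up to translations. Let $\varphi$ be the radial one, and put

$$V=12\chi p\,(-\Delta)^{-1}\varphi^2 .$$

Rescale a configuration $\eta$ by setting

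$$w^\kappa_\eta=\kappa^{-2}\sum_{y\in\mathbb Z^3}(\eta(y)-\rho)\,\delta_{y/\kappa}\ \in\ \mathcal H:=H^{-2}_{\rm loc}(\mathbb R^3).$$

Thus $w^\kappa_\eta\approx w$ means that the local density of $\eta$ is close to $\rho+\kappa^{-1}w(\cdot/\kappa)$. With $Y_1,\dots,Y_p$ i.i.d. with density $\varphi^2$, define

$$\Psi_\kappa(\eta,x)=\Big(w^\kappa_\eta\big(\tfrac{x_1}\kappa+\cdot\big),\ \big(\tfrac{x_j-x_1}\kappa\big)_{j\ge2}\Big),\qquad \Psi_*=\big(V(Y_1+\cdot),\ (Y_j-Y_1)_{j\ge2}\big).$$

**Theorem 1.3 (Shape).** *Let $d=3$ and $p\ge1$.*

*(i) For every bounded continuous function $\Phi$ on $\mathcal H\times\mathbb R^{3(p-1)}$,*

$$\lim_{\kappa\to\infty}\limsup_{t\to\infty}\big|\langle\Phi(\Psi_\kappa(\xi_s,X_s))\rangle_t-E\,\Phi(\Psi_*)\big|=0 .$$

*(ii) For $p\ge2$ there are $\xi$-measurable centers $\zeta_s\in\mathbb R^3$ with the following property. Let $\mu_s$ be the conditional law of $X^1_s/\kappa-\zeta_s$ given $\xi$. Then, as $t\to\infty$ followed by $\kappa\to\infty$,*

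$$\big(w^\kappa_{\xi_s}(\zeta_s+\cdot),\ \mu_s\big)\longrightarrow\big(V,\ \varphi^2(y)\,dy\big)\quad\text{in probability under }\langle\cdot\rangle_t .$$

### 1.4 Discussion

The work on catalytic media in [8, 9, 10] concerns the numbers $\lambda_p$. Gärtner and den Hollander, who treated independent random walks as catalyst, expected the high exceedances to form islands far from each other [8, Section 1.4]. They listed the geometry and the motion of the peaks as the first challenge for future work [8, Section 1.6]. Theorems 1.1–1.3 address this question for exclusion. Theorem 1.3 shows in particular that the maximizer of the polaron term in (1.3) is the actual shape of the peaks.

For time-independent potentials the corresponding results are those of Gärtner and den Hollander [7] and of Gärtner, König and Molchanov [11]. For a single moving catalyst, precise asymptotics were found by Schnitzler and Wolff [18]. We know of no earlier description of the peaks for a catalyst with infinitely many moving particles. Part (iii) of Theorem 1.1, which amounts to Conjecture 1.4.2 of [9], is an auxiliary step that makes the geometric statements unconditional. Its change of measure is related to the one Lacoin [12] used for polymers with spatial correlations.

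For $p=1$, $P_t$ is the annealed law of a walk that survives among the vacancies of $\xi$. For Poisson traps, Athreya, Drewitz and Sun proved subdiffusivity in $d=1$ [1] and an invariance principle in $d\ge6$, and conjectured diffusive behavior in all $d\ge3$ [2]. Theorem 1.2(ii) is in contrast with that prediction. Subdiffusivity for path measures with long-range pair interactions is studied by Betz, Schmidt and Sellke [3]. For the Fröhlich polaron, the passage from the free energy [6] to the path measure is due to Mukherjee and Varadhan [17].

Our main tool is the negative dependence theory of Borcea, Brändén and Liggett [4], in the version with particle creation due to Wagner [19]. It replaces the explicit formula that is available for independent catalysts. Section 4 uses the exponential conjugation of Davies [5]. The localization in Section 5 is inspired by Lieb and Thomas [14].

Three questions remain open. Theorems 1.2 and 1.3 concern typical times, and we do not prove that the profile at the final time converges. We expect the exponent $1/4$ to be sharp, but prove only the upper bound. Non-integer $p$ is not treated.

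### 1.5 Outline

In Section 2 we fix the paths and integrate out the catalyst. This gives a bound on the interaction between past and future, and a linear formula for the mean catalyst density. Section 3 derives Theorem 1.1. In Section 4 we show that the cloud around a peak changes very slowly, and deduce Theorem 1.2. Section 5 proves Theorem 1.3 by identifying the near-maximizers of (1.2).

The constants $c,C$ may depend on $d,\kappa,\rho,p$, and on $\varepsilon,N$ where these occur. They never depend on $t$ or on the paths. In Section 5 they do not depend on $\kappa$.

## 2 Integrating out the catalyst

Section 2.1 rewrites the moments in terms of two random sets. Section 2.2 contains the preparatory lemmas, and Section 2.3 the two key propositions.

### 2.1 Key objects

We use the graphical representation of exclusion [15, Chapter VIII]. Links are placed on each bond at rate $1/2d$, and the occupation variables are transported along the *lines* that follow the links. Each line is a simple random walk with rate $1$.

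Fix paths $X^1,\dots,X^p$ and put $v_s(\eta)=\sum_j(1-\eta(X^j_s))$. Place *marks* on each path at the times of a rate $1$ Poisson process. For a time interval $I$, let $N_I$ be the number of distinct lines that receive a mark during $I$. The probability that all marked points are occupied can be computed in two ways, which gives

$$W_I:=\mathbb E\exp\Big[-\int_Iv_s(\xi_s)\,ds\Big]=E\rho^{N_I},\qquad m_t(x)=e^{pt}\,\mathrm E_xW_{[0,t]}. \tag{2.1}$$

For $0\le s\le t$, let $A=A_s$ be the set of positions at time $s$ of the lines marked during $[0,s]$. Define $B=B_s$ in the same way for $[s,t]$. The sets $A$ and $B$ are independent, their sizes are dominated by Poisson variables, and $N_{[0,t]}=|A\cup B|$. Put

$$\alpha(y)=P(y\in A),\qquad\beta(y)=P(y\in B),\qquad a(s,y)=\sum_j\int_0^tp_{|s-\sigma|}(y-X^j_\sigma)\,d\sigma .$$

We have $\alpha(y)=1-Ee^{-\ell}$, where $\ell$ is the total time that the line through $(s,y)$ spends on the paths before time $s$. Hence

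$$\alpha(y)\le\sum_j\int_0^sp_{s-\sigma}(y-X^j_\sigma)\,d\sigma\le a(s,y)\le C,\qquad1-\alpha(y)\ge e^{-pG(0)}, \tag{2.2}$$

and symmetrically for $\beta$.

### 2.2 Preparatory lemmas

For bounded positive $z=(z_y)$, let $Q(z)=E\prod_{y\in A}z_y$. Let $P_z$ be the law of $A$ tilted by $\prod_{y\in A}z_y/Q(z)$.

**Lemma 2.1.** *Let $0<r\le1$ and $z_y\ge r$ for all $y$. Then:*

*(a) $P_z(y,y'\in A)\le P_z(y\in A)P_z(y'\in A)$ for $y\ne y'$.*

*(b) $\dfrac{P_z(y\in A)}{P_z(y\notin A)}\le\dfrac{z_y}r\,\dfrac{\alpha(y)}{1-\alpha(y)}$. In particular, $P_z(y\in A)\le z_y\alpha(y)/r$.*

*(c) $Q(z)\le E\big(r^{|A|}\big)\exp\big[r^{-1}\sum_y(z_y-r)\alpha(y)\big]$.*

*The same holds for $B$, and for marks placed at a constant rate on a finite set of sites.*

*Proof.* It suffices to keep only the links in a large box, since $A$ is almost surely unchanged once the box is large enough. Then $Q$ is a multi-affine polynomial. We claim that it is *stable*, that is, nonzero when all variables lie in the open upper half-plane.

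The set $A_s$ starts empty and evolves as an exclusion process with creation of particles. The exclusion dynamics preserves stability [4, Proposition 5.1]. So does creation at a site $y$ (see [19]). Indeed, it maps $Q$ to $(1-\theta+\theta z_y)\,Q\big(\dots,\frac{z_y}{1-\theta+\theta z_y},\dots\big)$ for some $\theta\in(0,1)$, and this substitution preserves the upper half-plane. The claim follows from Trotter's formula and Hurwitz's theorem.

Write $Q=Q_0+z_yQ_1$, where we may assume that $Q_1\not\equiv0$, and put $R=Q_0/Q_1$. The odds of $\{y\in A\}$ under $P_z$ equal $z_y/R(z)$. By stability, $\operatorname{Im}R\ge0$ when all variables lie in the upper half-plane. Hence $R$ is nondecreasing in each variable on the positive orthant. Differentiating $P_z(y\in A)$ with respect to $\log z_{y'}$ gives (a).

The function $\theta\mapsto R(\theta,\dots,\theta)$ is a real rational Pick function without poles on $(0,\infty)$. It therefore has the form $c_0+c_1\theta-\sum_i c_i'/(\theta+\theta_i)$ with $c_i',\theta_i\ge0$. So it is concave on $(0,\infty)$, and it is also positive there. Thus
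$$R(z)\ge R(r,\dots,r)\ge rR(1,\dots,1),$$
which is (b).

Finally, (b) gives $\partial_{z_y}\log Q\le\alpha(y)/r$ on $\{z\ge r\}$. Integration yields (c). ∎

For $F$ in the form domain of $H$, call $\operatorname{def}(F)=(F,(\Lambda_p-H)F)\ge0$ the *deficiency* of $F$. By a *jump* we mean the exchange across a given bond, or a given step of a given walk. The symbol $\nabla$ denotes the change caused by the jump. We will need the standard IMS localization formula.

**Lemma 2.2.** *If $\Theta_k(\eta,x)$ are real functions with $\sum_k\Theta_k^2=1$, then*

$$\sum_k\operatorname{def}(\Theta_kF)\le\operatorname{def}(F)+\|F\|^2\sum_{\rm jumps}{\rm rate}\cdot\sup\sum_k|\nabla\Theta_k|^2 .$$

*Proof.* If $F'$ is the value of $F$ after the jump, then $\sum_k|\nabla(\Theta_kF)|^2=|\nabla F|^2+FF'\sum_k|\nabla\Theta_k|^2$. ∎

In $d=3$ we use the following standard bounds, valid for $k=0,1,2$ and $1\le r\le\infty$:

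$$\|\nabla^kp_\sigma\|_r\le C(1+\sigma)^{-\frac k2-\frac32(1-\frac1r)},\qquad p_\sigma(y)\le\frac{C}{(1+\sigma)^{3/2}}e^{-c|y|^2/(\sigma+|y|)}. \tag{2.3}$$

Moreover, for $\sigma\ge1$ and $|y|\le\sqrt\sigma$,

$$p_\sigma(y)\ge c\sigma^{-3/2},\qquad p_\sigma(0)-p_\sigma(y)\ge c|y|^2\sigma^{-5/2}. \tag{2.4}$$

### 2.3 Key propositions

**Proposition 2.3 (Cutting time).** *For $d\ge3$, all paths and all $0\le s\le t$,*

$$W_{[0,s]}W_{[s,t]}\le W_{[0,t]}\le e^{C\sqrt s}\,W_{[0,s]}W_{[s,t]}.$$

*Proof.* The lower bound follows from $|A\cup B|\le|A|+|B|$.

For the upper bound, condition on $B$ and apply Lemma 2.1(c) with $r=\rho$, $z=1$ on $B$ and $z=\rho$ off $B$. Then apply it to $B$ with $r=\rho$ and $z_y=\rho e^{\alpha(y)/\rho}$. This gives

$$E\rho^{|A\cup B|}\le E\rho^{|A|}\;E\prod_{y\in B}\rho e^{\alpha(y)/\rho}\le E\rho^{|A|}\,E\rho^{|B|}\exp\Big[C\sum_y\alpha(y)\beta(y)\Big].$$

By (2.2) and the Chapman–Kolmogorov equation,
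$$\sum_y\alpha(y)\beta(y)\le p^2\int_0^s\!\!\int_0^\infty p_{\sigma+\sigma'}(0)\,d\sigma'd\sigma\le C\sqrt s .$$
∎

Next let $d=3$, abbreviate $W=W_{[0,t]}$, and define the mean cloud

$$n(s,y)=E_t\big(\xi_s(y)\mid X\big)-\rho .$$

For a bond $b=(y,y')$, oriented along a coordinate axis, write $\nabla_bh=h(y')-h(y)$ and $a(s,b)=a(s,y)+a(s,y')$.

**Proposition 2.4 (Linear response).** *For all paths there are functions $q^\pm_j(\sigma)\in[c,C]$ and $J^\pm(\sigma,b)$, with $|J^\pm(\sigma,b)|\le Ca(\sigma,b)^3$, such that*

$$\int_0^t\sum_jq_j^\pm(\sigma)\,d\sigma=\partial_\rho\log W \tag{2.5}$$

*and*

$$\begin{aligned}n(s,y)={}&\chi\sum_j\int_0^tp_{|s-\sigma|}(y-X^j_\sigma)\,q_j^\pm(\sigma)\,d\sigma\\&+\int_0^t\sum_b\nabla_bp_{|s-\sigma|}(y-\cdot)\,J^\pm(\sigma,b)\,d\sigma+O\big(a(s,y)^2\big).\end{aligned} \tag{2.6}$$

*In (2.6), $\pm$ is the sign of $\sigma-s$. The constants are locally uniform in $\rho$.*

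*Proof.* **1. The conditional law of the catalyst.** Identify $\eta$ with its set of occupied sites, and put $f_s(\eta)=P(A_s\subset\eta)$ and $g_s(\eta)=P(B_s\subset\eta)$. Given $X$, the law of $\xi_s$ under $P_t$ is $f_sg_s\,\nu/W$. Let $\widetilde P$ be the law of $(A,B)$ tilted by $\rho^{|A\cup B|}/W$. Then

$$n(s,y)=(1-\rho)\widetilde P(y\in A\cup B).$$

Under $\widetilde P(\cdot\mid B)$, the set $A$ has law $P_z$ with $z=1$ on $B$ and $z=\rho$ off $B$. By Lemma 2.1 and (2.2), for $y\neq y'$,

$$\widetilde P(y\in A\mid B)\le Ca(s,y),\quad\widetilde P(y,y'\in A\mid B)\le Ca(s,y)a(s,y'),\quad\widetilde P(y\notin A\mid B)\ge c. \tag{2.7}$$

The same bounds hold with $A$ and $B$ exchanged.

For a function $f$ on $\Omega$, let $f^1$ and $f^0$ be its values with $\eta(y)$ set to $1$ and to $0$, and let $D_yf=f^1-f^0$. With the inner product of $L^2(\nu)$, define

$$M(s,y)=(D_yf_s,g_s)/W,\qquad M'(s,y)=(f_s,D_yg_s)/W .$$

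Then $\rho M=\widetilde P(y\in A)-(1-\rho)\widetilde P(y\in A\cap B)$, and symmetrically for $M'$. So (2.7) gives

$$n=\chi(M+M')+O(a^2). \tag{2.8}$$

**2. A heat equation for $M$.** We have $\partial_sf_s=(L-v_s)f_s$ and $\partial_sg_s=-(L-v_s)g_s$. Termwise differentiation is justified because $|A|$ and $|B|$ have all moments. Therefore

$$W\partial_sM(s,y)=([D_y,L]f_s,g_s)-([D_y,v_s]f_s,g_s).$$

Only bonds $b=\{y,y'\}$ contribute to the first commutator. Since $f$ is affine in $\eta(y)$ and in $\eta(y')$,

$$[D_y,\Pi_b]f=\Pi_b(D_{y'}-D_y)f=(D_{y'}-D_y)f-2\big(\eta(y)-\eta(y')\big)D_yD_{y'}f .$$

Also $-[D_y,1-\eta(y)]f=\eta(y)f^0+(1-\eta(y))f^1$. Hence

$$\partial_sM(s,y)=\tfrac16\Delta M(s,y)+\sum_jq^-_j(s)1\{X^j_s=y\}-\tfrac13\sum_{y'\sim y}I(s;y,y'), \tag{2.9}$$

where, with $y=X^j_s$ in the first formula,

$$q^-_j(s)=\frac{\big(\eta(y)f_s^0+(1-\eta(y))f_s^1,\ g_s\big)}W,\qquad I(s;y,y')=\frac{\big((\eta(y)-\eta(y'))D_yD_{y'}f_s,\ g_s\big)}W .$$

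**3. Bounds on the coefficients.** We have $q_j^-\le(f_s^1,g_s)/W\le1/\rho$. By (2.7), also
$$q_j^-\ge(\eta(y)f^0_s,g_s)/W\ge\rho\widetilde P(y\notin A)\ge c .$$

The function $I$ is antisymmetric in $(y,y')$. A pair $(A,B)$ contributes to it only if $y,y'\in A$ and exactly one of $y,y'$ lies in $B$. So (2.7) gives $|I|\le Ca(s,b)^3$.

**4. Conclusion.** Solve (2.9) by Duhamel's formula, starting from $M(0,\cdot)=0$, and sum by parts in the last term. This gives the part $\sigma<s$ of (2.6), with $J^-=\chi I/3$. Summing (2.9) over $y$ gives
$$\int_0^t\sum_jq_j^-=\sum_yM(t,y)=E\big(|A_t|\rho^{|A_t|-1}\big)/W=\partial_\rho\log W .$$
The function $M'$ is treated by reversing time, and (2.8) completes the proof. ∎

The error terms become small after smoothing. For $T\ge2$, put
$$S_T(s,z)=\sum_yp_T(z-y)\,n(s,y).$$

**Lemma 2.5.** *Uniformly in the paths and in $s,z$,*

$$\sum_y|\nabla^kp_T(z-y)|\,a(s,y)^3\le CT^{-(3+k)/2}\log^3T,\qquad k=1,2. \tag{2.10}$$

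*Moreover,*

$$S_T(s,z)=\chi\sum_j\int_0^tp_{T+|s-\sigma|}(z-X^j_\sigma)\,q_j^\pm(\sigma)\,d\sigma+\mathcal R(s,z), \tag{2.11}$$

*with $|\mathcal R|\le CT^{-1}\log^3T$ and $|\nabla_z\mathcal R|\le CT^{-3/2}\log^3T$.*

*Proof.* Write $a(s,\cdot)=a'+a''$, where $a'$ is the contribution of $|\sigma-s|\le T$. By (2.3),
$$\|a'\|_3\le C\log T,\qquad\|a'\|_2\le CT^{1/4},\qquad\|a''\|_\infty\le CT^{-1/2}.$$
Pair powers of $a'$ with $\|\nabla^kp_T\|_\infty$, and powers of $a''$ with $\|\nabla^kp_T\|_1$. This gives (2.10). It also gives $\sum_y|\nabla^kp_T(z-y)|a(s,y)^2\le CT^{-(2+k)/2}$ for $k=0,1$.

Now convolve (2.6) with $p_T$, use (2.10) with $T+|s-\sigma|$ in place of $T$, and integrate over $\sigma$. ∎

## 3 Proof of Theorem 1.1: size of the islands

Section 3.1 shows that walks started far apart grow too slowly. Section 3.2 combines this with Proposition 2.3 to prove (i) and (ii). Section 3.3 proves (iii).

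### 3.1 Separated walks

**Lemma 3.1.** *If $\lambda_p>\lambda_{p-1}$, then there are $\delta,K,C>0$ such that*

$$m_s(x)\le Ce^{(\Lambda_p-2\delta)s}\qquad\text{whenever }\operatorname{diam}x\ge Ks .$$

*Proof.* We may assume that $s\ge1$. Some coordinate splits the starting points into two groups, of sizes $k$ and $p-k$, at distance at least $Ks/(p\sqrt d)$. Let $\ell$ be one tenth of this number.

For $i=1,2$, let $\mathcal G_i$ be the following event. During $[0,s]$, the walks of group $i$ stay within distance $\ell$ of their starting points, and each line through one of their marks stays within distance $\ell$ of that mark. For large $K$, Poisson tail bounds give $P(\mathcal G_i^c)\le Ce^{-ps}$.

Let $N_i$ be the number of lines marked by group $i$. The variables $\rho^{N_i}1_{\mathcal G_i}$, $i=1,2$, depend on disjoint sets of bonds and walks, so they are independent. On $\mathcal G_1\cap\mathcal G_2$ we have $N_{[0,s]}=N_1+N_2$. By (2.1) and Hölder's inequality,

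$$m_s(x)\le\mathbb E\,u(0,s)^k\;\mathbb E\,u(0,s)^{p-k}+C .$$

The claim follows because $\Lambda_k+\Lambda_{p-k}\le p\lambda_{p-1}<\Lambda_p$ and $\Lambda_p>0$. ∎

### 3.2 Proof of (i) and (ii)

Assume that $\lambda_p>\lambda_{p-1}$, and put $r=\operatorname{diam}x$.

**Upper bound in (1.5).** Let $U_s(y)=\mathrm E_0\big[\exp\int_0^s\xi_\sigma(X^1_\sigma)d\sigma;\ X^1_s=y\big]$ and

$$Z_s^==\sum_y\mathbb E\,U_s(y)^p=e^{ps}\,\mathrm E_0\big[W_{[0,s]};\ X^1_s=\dots=X^p_s\big].$$

The sites with $|y|>s^2$ contribute $o(1)$ to $\sum_yU_s(y)$. Applying Hölder's inequality to the remaining sites gives $Z_s^=\ge e^{\Lambda_ps-o(s)}$. Hence $Z^=_s\ge ce^{(\Lambda_p-\delta)s}$ for all $s\ge0$.

By Proposition 2.3 and the Markov property of $X$,

$$Z_t\ge Z_s^=Z_{t-s},\qquad m_t(x)\le e^{C\sqrt s}\,m_s(x)\,Z_{t-s}.$$

Take $s=(r/K)\wedge t$. Lemma 3.1 then gives $m_t(x)\le Ce^{C\sqrt s-\delta s}Z_t$, as required.

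**Lower bound in (1.5).** The case $r=0$ is trivial. If $1\le r\le t$, then with probability at least $e^{-Cr}$ all walks are at $x_1$ at time $r$. So $m_t(x)\ge e^{-Cr}Z_{t-r}\ge e^{-(C+p)r}Z_t$. If $r>t$, then $m_t(x)\ge1\ge e^{-pt}Z_t$.

**Converse.** As $|y|\to\infty$, $m_t(0,\dots,0,y)$ tends to $\mathbb Eu(0,t)^{p-1}\,\mathbb Eu(0,t)$. Thus (1.5) implies $\Lambda_{p-1}+\Lambda_1<\Lambda_p$. If $\lambda_p=\lambda_{p-1}$, then convexity would make $k\mapsto\Lambda_k$ linear on $\{0,\dots,p\}$, which contradicts this inequality.

**Proof of (ii).** Markov's inequality and $\lambda_p>\lambda_1$ give $\mathbb P(0\in\Gamma_t)\le Ce^{-ct}$.

Suppose that $u(0,t)\ge e^{\lambda_pt}$, and that $u(y,t)<u(0,t)$ for all $R<|y|\le2t$. Then the maximizer of $u(\cdot,t)$ over $\{|y|\le2t\}$ lies within distance $R$ of $0$ and belongs to $\Gamma_t$. Hence the left-hand side of (1.6) is at most

$$e^{\lambda_pt}\,\mathbb Eu(0,t)^{p-1}+\sum_{R<|y|\le2t}\mathbb E\big[u(0,t)^{p-1}u(y,t)\big].$$

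The first term is at most $Ce^{-ct}Z_t$. By (1.5), the second is at most $Ce^{-cR}Z_t$. ∎

### 3.3 Proof of (iii)

Let $d=3$. By convexity it suffices to show that $\Lambda_2(\rho)>2\Lambda_1(\rho)$. Let $\rho'=\rho+\delta$ with $\delta>0$ small. Since $q_1^-\ge c$, (2.5) gives

$$\Lambda_1(\rho')\ge\Lambda_1(\rho)+c\delta. \tag{3.1}$$

Let $\Box=[-R,R]^3$, and let $u_\Box(x,t)$ be the Feynman–Kac expectation restricted to walks that stay in $\Box$. Apply Lemma 2.2 with $p=1$, at density $\rho'$, to a smooth partition in $x$ on scale $R$. After a translation, we obtain a bounded normalized $F\ge0$, supported in $\Omega\times\Box$, with deficiency at most $CR^{-2}$. Jensen's inequality for the semigroup killed outside $\Box$ then gives

$$\liminf_{t\to\infty}\frac1t\log\max_{x\in\Box}\mathbb E_{\rho'}u_\Box(x,t)\ge\Lambda_1(\rho')-CR^{-2}. \tag{3.2}$$

Let $\mathcal N$ be the number of lines that visit $\Box$ during $[0,t]$. Given the links, $u_\Box$ depends only on the occupation variables of these lines. Change their density from $\rho$ to $\rho'$ and use the Cauchy–Schwarz inequality:

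$$\big(\mathbb E_{\rho'}u_\Box(x,t)\big)^2\le\mathbb E_\rho u(0,t)^2\;E(1+\delta^2/\chi)^{\mathcal N}\le\mathbb E_\rho u(0,t)^2\,e^{\delta^2E\mathcal N/\chi}. \tag{3.3}$$

The last step is Lemma 2.1(c) with $r=1$, for marks placed on $\Box$ at a rate tending to infinity.

A line that visits $\Box$ spends on average a time at least $cR^2$ in $2\Box$ during the next $R^2$ time units. The total time spent there by all lines up to time $t+R^2$ is $|2\Box|(t+R^2)$. So $E\mathcal N\le CR(t+R^2)$.

Combining (3.1)–(3.3), we get

$$\Lambda_2(\rho)-2\Lambda_1(\rho)\ge2c\delta-CR^{-2}-C\delta^2R .$$

This is positive for $\delta=\varepsilon/R$, with $\varepsilon$ small and then $R$ large. ∎

## 4 Proof of Theorem 1.2: motion and cloud

Throughout this section $d=3$. Section 4.1 bounds time averages by operator norms and proves (i). Section 4.2 shows that the cloud is almost frozen. Sections 4.3 and 4.4 prove (ii) and (iii).

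### 4.1 Spectral bounds

For a functional $\Phi\ge0$ of $(\xi_s,X_s)_{s\in[0,\tau]}$, define

$$(T_\Phi F)(\eta,x)=\mathbb E_\eta\mathrm E_x\Big[e^{\int_0^\tau\sum_j\xi_s(X^j_s)ds}\,\Phi\,F(\xi_\tau,X_\tau)\Big].$$

Thus $T_1=e^{\tau H}$. We write $\Phi(s)$ for $\Phi$ evaluated on the window $[s,s+\tau]$.

**Lemma 4.1.** *(a) If $\Phi\ge0$ is bounded, then $\langle\Phi\rangle\le e^{-\Lambda_p\tau}\|T_\Phi\|$.*

*(b) If $\Phi(\eta,x)$ is bounded and $\theta>0$, then $\sup\operatorname{Sp}(H+\theta\Phi)\ge\Lambda_p+\theta\langle\Phi\rangle$.*

*Proof.* Fix $s_0\in[0,\tau)$ and let $k_0=\lfloor t/\tau\rfloor-1$. Paths that leave the ball of radius $t^2$ have superexponentially small probability. The indicator of this ball has polynomially large norm. So the Markov property and (1.2) give

$$E_t\prod_{k=0}^{k_0-1}\big(1+\theta\Phi(s_0+k\tau)\big)\le\frac{e^{o(t)}}{Z_t}\|T_1+\theta T_\Phi\|^{k_0}\le e^{o(t)}\big(1+\theta e^{-\Lambda_p\tau}\|T_\Phi\|\big)^{k_0}.$$

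Apply Jensen's inequality, average over $s_0$, and let $t\to\infty$ and then $\theta\downarrow0$. This gives (a). The same argument applied to $E_t\exp[\theta\int_0^t\Phi(s)\,ds]$ gives (b). ∎

**Lemma 4.2.** *Let $h(\eta,x)$ satisfy $|\nabla h|\le1$ and $\sum_{\rm jumps}\sup|\nabla h|<\infty$. Put $\gamma_h=\sum_{\rm jumps}{\rm rate}\cdot\sup|\nabla h|^2$. Then the indicator $\Phi$ of $\{|h(\xi_\tau,X_\tau)-h(\xi_0,X_0)|\ge K\}$ satisfies*

$$\|T_\Phi\|\le2e^{-K+\tau(\Lambda_p+\gamma_h)}.$$

*Proof.* The operator $e^{-h}He^h$ is a bounded perturbation of $H$. By reversibility, its quadratic form on real functions exceeds that of $H$ by

$$\sum_{\rm jumps}{\rm rate}\cdot\int(\cosh\nabla h-1)FF'\le\gamma_h\|F\|^2 .$$

So its semigroup at time $\tau$ has norm at most $e^{\tau(\Lambda_p+\gamma_h)}$. This semigroup is the operator $T$ associated with the functional $e^{h(\xi_\tau,X_\tau)-h(\xi_0,X_0)}$. Use this for $\pm h$, together with the positivity of the kernels. ∎

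Taking $h$ linear in $x_1$, we get

$$\big\langle1\{|X^1_{s+\tau}-X^1_s|\ge r\}\big\rangle\le Ce^{-cr^2/(r+\tau)}. \tag{4.1}$$

**Proof of Theorem 1.2(i).** Let $p\ge2$, $\Sigma=\{\operatorname{diam}x\ge r\}$, $\tau=r/K$ with $K$ from Lemma 3.1, and $\mathcal T=1_\Sigma e^{\tau H}1_\Sigma$. Let $F$ be bounded and finitely supported in $x$. Cutting off one time interval after another with Proposition 2.3 gives

$$(F,\mathcal T^kF)\le C_F\Big(e^{C\sqrt\tau}\sup_{x\in\Sigma}m_\tau(x)\Big)^k,\qquad k\ge1 .$$

Such $F$ are dense, and $\mathcal T$ is self-adjoint and nonnegative. By Theorem 1.1(iii) and Lemma 3.1, it follows that $\|\mathcal T\|\le Ce^{(\Lambda_p-\delta)\tau}$. Since $\|1_\Sigma e^{\tau H/2}\|^2=\|\mathcal T\|$, Lemma 4.1(a) with window length $\tau/2$ gives the claim. ∎

### 4.2 Freezing of the cloud

A family of events indexed by a large parameter $T$ is called *negligible* if its average $\langle\cdot\rangle$ is $O(T^{-N})$ for every $N$. A union of polynomially many uniformly negligible families is negligible. Below, $T$ and $\tau$ are always fixed powers of each other.

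Write $\mathbf d=X^1_{s+\tau}-X^1_s$. Call $\gamma>0$ *admissible* if $\{|\mathbf d|>\tau^{\gamma+\varepsilon}\}$ is negligible for every $\varepsilon>0$. By (4.1), $1/2$ is admissible. We must show that $1/4$ is.

**Lemma 4.3.** *Let $\gamma$ be admissible and $\varepsilon>0$. Outside a negligible family,*

$$|X^j_\sigma-X^1_s|\le T^\varepsilon(1+|\sigma-s|)^\gamma \tag{4.2}$$

*holds for all $j$ and all $|\sigma-s|\le T^{10}$, except for a set of $\sigma$ of measure at most $T^{-10}$.*

*Proof.* For a fixed value of $\sigma-s$, the failure of (4.2) is negligible, uniformly in that value. To see this, bound $|X^j_\sigma-X^1_\sigma|$ by Theorem 1.2(i). Bound $|X^1_\sigma-X^1_s|$ by (4.1) if $|\sigma-s|\le T^\varepsilon$, and by admissibility otherwise. Now integrate over $\sigma$ and use Markov's inequality. ∎

**Lemma 4.4.** *Let $\varepsilon>0$ and $2\le T\le\tau$. Outside a negligible family, $|\mathbf d|\le\tau$ and*

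$$\big|\nabla_z^k\big(S_T(s+\tau,z)-S_T(s,z)\big)\big|\le\tau^{1/2+\varepsilon}\,T^{-5/4-k/2}\qquad\text{for }|z-X^1_s|\le2\tau,\ k=0,1 .$$

*Proof.* By (4.1) we may assume that $|\mathbf d|\le\tau$. Let $\phi$ be a component of $\nabla^kp_T$, so that $\|\nabla\phi\|_2\le CT^{-5/4-k/2}$. For $z\in\mathbb Z^3$, put

$$h_z(\eta)=\frac{\sum_y\phi(z-y)\eta(y)}{\sqrt\tau\,\|\nabla\phi\|_2}.$$

Then $|\nabla h_z|\le1$ and $\gamma_{h_z}\le1/\tau$. By Lemma 4.2, the indicator $\Phi_z$ of $\{|h_z(\xi_\tau)-h_z(\xi_0)|\ge\tau^{\varepsilon/2}\}$ satisfies $\|T_{\Phi_z}\|\le Ce^{\Lambda_p\tau-\tau^{\varepsilon/2}}$.

Fix $v\in\mathbb Z^3$ and let $\Phi=\Phi_{X^1_0+v}\,1\{|X^1_\tau-X^1_0|\le\tau\}$. Summing over the starting point $x_1$, we get

$$\|T_\Phi F\|^2\le\sum_{x_1}\big\|T_{\Phi_{x_1+v}}\big(F1_{\{|\cdot_1-x_1|\le\tau\}}\big)\big\|^2\le C\tau^3\sup_z\|T_{\Phi_z}\|^2\,\|F\|^2 .$$

By Lemma 4.1(a), these events are negligible, and so is their union over $|v|\le2\tau$.

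By Markov's inequality, the conditional probability of this union given $X$ is at most $\tau^{-2}$ outside a negligible family. The sums $\sum_y\phi(z-y)\xi_s(y)$ are bounded, so taking the conditional expectation given $X$ proves the claim. ∎

### 4.3 Proof of Theorem 1.2(ii)

The walk sits near the top of its cloud, and the cloud hardly moves. We first use the height of the cloud and then its curvature. In both steps $\varepsilon$ is small and $\tau$ is large. We work outside the negligible families of Lemma 4.4 and of Lemma 4.3, the latter applied at the times $s$ and $s+\tau$. The exceptional values of $\sigma$ in Lemma 4.3 make a contribution smaller than all terms displayed below.

**Step 1: $1/3$ is admissible.** Take $\gamma=1/2$ in (4.2), and define $T$ by $\tau=T^{3/2-10\varepsilon}$.

In (2.11) at time $s+\tau$, keep only the $\sigma$ with $1+|\sigma-s-\tau|\le T^{1-2\varepsilon}$. For these, $|X^1_\sigma-X^1_{s+\tau}|\le\sqrt T$. So (2.4) gives

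$$S_T(s+\tau,X^1_{s+\tau})\ge cT^{-1/2-2\varepsilon}.$$

Suppose that $|\mathbf d|\ge T^{1/2+5\varepsilon}$. For $|\sigma-s|\le T^{1+6\varepsilon}$, (4.2) gives $|X^1_{s+\tau}-X^j_\sigma|\ge\frac12T^{1/2+5\varepsilon}$. By (2.3), these $\sigma$ contribute $O(e^{-cT^{4\varepsilon}})$ to $S_T(s,X^1_{s+\tau})$. Bounding the kernel by its maximum for the other $\sigma$, we get

$$S_T(s,X^1_{s+\tau})\le CT^{-1/2-3\varepsilon}.$$

By Lemma 4.4, the two left-hand sides differ by at most $\tau^{1/2+\varepsilon}T^{-5/4}\le T^{-1/2-3\varepsilon}$. This is a contradiction. Hence $|\mathbf d|<T^{1/2+5\varepsilon}$, and since $\varepsilon$ is arbitrary, $1/3$ is admissible.

**Step 2: if $\gamma\in(\frac14,\frac13]$ is admissible, then so is $2\gamma/(4\gamma+1)$.** Take $T=\tau^{2/(4\gamma+1)}\le\tau$. We may assume that $|\mathbf d|\le\tau^{\gamma+\varepsilon}\le\sqrt T$. For $T'\ge T$ and all $y$, (2.3) and (2.4) give

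$$p_{T'}(y)-p_{T'}(y\pm\mathbf d)\ge\big(c|\mathbf d|^2-C|y||\mathbf d|\big)T'^{-5/2}.$$

Insert this into (2.11), with $T'=T+|\sigma-s|$ and $y=X^1_s-X^j_\sigma$. Use $c\le q_j^\pm\le C$, the bound (4.2), and the bound on $\nabla\mathcal R$. The times with $|\sigma-s|>T^{10}$ contribute $O(|\mathbf d|T^{-10})$. We obtain

$$S_T(s,X^1_s)-S_T(s,X^1_{s+\tau})\ge c|\mathbf d|^2T^{-3/2}-C|\mathbf d|\,T^{\gamma+\varepsilon-3/2}.$$

The same bound holds for $S_T(s+\tau,X^1_{s+\tau})-S_T(s+\tau,X^1_s)$.

The sum of these two differences is the increment of $S_T(s+\tau,\cdot)-S_T(s,\cdot)$ from $X^1_s$ to $X^1_{s+\tau}$. By Lemma 4.4 with $k=1$, it is at most $C|\mathbf d|\tau^{1/2+\varepsilon}T^{-7/4}$. Therefore

$$|\mathbf d|\le CT^{\gamma+\varepsilon}+C\tau^{1/2+\varepsilon}T^{-1/4}\le C\tau^{2\gamma/(4\gamma+1)+\varepsilon}.$$

The iterates of $\gamma\mapsto2\gamma/(4\gamma+1)$, started from $1/3$, decrease to $1/4$. ∎

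### 4.4 Proof of Theorem 1.2(iii)

Let $r=|y|$ be large. Apply Lemma 4.3 with $T=r$, $\gamma=1/3$ and $\varepsilon$ small. Outside a negligible family, and up to exceptional times of measure $r^{-10}$,

$$|X^j_\sigma-X^1_s|\le r^{7/8}\qquad\text{for }|\sigma-s|\le2r^{5/2}.$$

By (2.3), it follows that $a(\sigma,z)\le C/r$ whenever $|\sigma-s|\le r^{3/2}$ and $|z-X^1_s|\ge r/2$. We now evaluate the three terms of (2.6) at the site $X^1_s+y$.

The last term is $O(r^{-2})$.

In the middle term, the times with $|\sigma-s|>r^{3/2}$ contribute $O(r^{-3/2}\log^3r)$ by (2.10). For the other times, the bonds within distance $r/4$ of $X^1_s+y$ contribute $O(r^{3/4}r^{-3})$. The remaining bonds contribute $O(e^{-c\sqrt r})$.

In the first term, replace $p_{|s-\sigma|}(X^1_s+y-X^j_\sigma)$ by $p_{|s-\sigma|}(y)$. The times with $|\sigma-s|>r^{5/2}$ give an error $O(r^{-5/4})$. The times with $r^{19/10}\le|\sigma-s|\le r^{5/2}$ give $O(r^{7/8-19/10})$, by the gradient bound in (2.3). For shorter times both kernels are $O(e^{-cr^{1/10}})$.

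Hence, outside a negligible family,

$$n(s,X^1_s+y)=\chi\sum_j\int_0^tp_{|s-\sigma|}(y)\,q_j^\pm(\sigma)\,d\sigma+o(1/r).$$

Both $n$ and the integral are bounded. Average over $s$, use (2.5), and note that $E_t\,\partial_\rho\log W=\partial_\rho\log Z_t$. This gives

$$\limsup_{t\to\infty}\Big|\langle\xi_s(X^1_s+y)-\rho\rangle_t-2\chi G(y)\,\tfrac1t\partial_\rho\log Z_t\Big|=o(1/r).$$

By (2.1), $\log Z_t$ is convex in $\log\rho$. So $\Lambda_p$ is differentiable outside a countable set, and $t^{-1}\partial_\rho\log Z_t\to\partial_\rho\Lambda_p$ wherever the derivative exists. It is positive because $q_j^\pm\ge c$. ∎

## 5 Proof of Theorem 1.3: shape

Again $d=3$. Section 5.1 gives a priori bounds for states of small deficiency, and Section 5.2 a stability property of the limiting problem. Sections 5.3 and 5.4 prove (i) and (ii).

A *state* is a normalized function $F(\eta,x)\ge0$ that depends on finitely many coordinates of $\eta$ and has finite support in $x$. States suffice to approach the supremum in the Rayleigh–Ritz formula. Let $\langle\cdot\rangle_F$ be the expectation with weight $F^2$, and let $\bar\eta=\eta-\rho$. Put

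$$\mathcal D=\frac1{12}\sum_b\|\Pi_bF-F\|^2,\qquad\mathcal K=\sum_{j=1}^p\sum_{i=1}^3\|\nabla_{j,i}F\|^2,$$

where $\nabla_{j,i}$ is the forward difference in the $i$-th coordinate of $x_j$. The energy of $F$ is

$$\mathcal E(F)=(F,HF)-p\rho=\sum_j\langle\bar\eta(x_j)\rangle_F-\mathcal D-\kappa\mathcal K .$$

### 5.1 A priori bounds

**Lemma 5.1.** *Let $F$ be a state. Let $Y=\sum_y\phi(y)\bar\eta(y)$, where $\phi\in\ell^1$ may depend on $x$, in which case its norms are suprema over $x$. Then*

$$|\langle Y\rangle_F|\le C\|\phi\|_{6/5}\mathcal D^{1/2},\qquad\langle Y^2\rangle_F^{1/2}\le\|\phi\|_2+C\|\phi\|_{6/5}\mathcal D^{1/2}. \tag{5.1}$$

*If $f(\eta,x)$ is bounded and, for each $x$, depends on at most $k$ sites, then*

$$\Big|\Big\langle f-\int f\,d\nu\Big\rangle_F\Big|\le Ck\|f\|_\infty\mathcal D^{1/2}. \tag{5.2}$$

*Proof.* It suffices to argue for fixed $x$, keeping track of the factor $\|F(\cdot,x)\|$, and then to sum over $x$.

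Let $E_y$ be the average over $\eta(y)$, and let $\omega(y)=\|(1-E_y)F\|$. For $b=\{y,y'\}$ we have $\Pi_bE_y=E_{y'}\Pi_b$, and so $|\omega(y)-\omega(y')|\le\|\Pi_bF-F\|$. The discrete Sobolev inequality gives $\|\omega\|_\infty\le\|\omega\|_6\le C\mathcal D^{1/2}$.

Averaging $F$ over $k$ sites changes it by at most $k\|\omega\|_\infty$ in norm. This proves (5.2). The first bound in (5.1) follows from $|(F,\bar\eta(y)F)|\le2\|F\|\,\omega(y)$.

For the second bound, write

$$YF=\sum_y\phi(y)\bar\eta(y)E_yF+\sum_y\phi(y)\bar\eta(y)(1-E_y)F .$$

The last sum has norm at most $\sum|\phi|\omega$. For $y\neq y'$, orthogonality gives

$$\big|(\bar\eta(y)E_yF,\ \bar\eta(y')E_{y'}F)\big|=\big|\big(\bar\eta(y)E_y(1-E_{y'})F,\ \bar\eta(y')E_{y'}(1-E_y)F\big)\big|\le\omega(y)\omega(y').$$

So $\|YF\|\le\|\phi\|_2\|F\|+2\sum|\phi|\omega$. Now use Hölder's inequality. ∎

Let $\psi_T=\frac16\int_0^Tp_\sigma*\bar\eta\,d\sigma$, so that $\bar\eta=-\Delta\psi_T+p_T*\bar\eta$. For $0\le T_0\le T$ we split the potential as

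$$\bar\eta=-\Delta\psi_{T_0}-\Delta(\psi_T-\psi_{T_0})+p_T*\bar\eta. \tag{5.3}$$

Summation by parts in $x_j$, the Cauchy–Schwarz inequality, (5.1) and (2.3) give

$$\begin{aligned}|\langle\Delta(\psi_T-\psi_{T_0})(x_j)\rangle_F|&\le C\mathcal K^{1/2}\big((1+T_0)^{-1/4}+T^{1/4}\mathcal D^{1/2}\big),\\ |\langle p_T*\bar\eta\,(x_j)\rangle_F|&\le CT^{-1/4}\mathcal D^{1/2}.\end{aligned} \tag{5.4}$$

With $T_0=0$ and $T$ a small multiple of $\kappa^2$, this yields $\mathcal E(F)\le C/\kappa-\frac12(\mathcal D+\kappa\mathcal K)$. Consequently,

$$\mathcal E(F)\ge0\quad\Longrightarrow\quad\mathcal D\le C/\kappa,\quad\mathcal K\le C/\kappa^2. \tag{5.5}$$

### 5.2 The limiting variational problem

Let $w\in L^6(\mathbb R^3)$ with $\nabla w\in L^2$, and let $f\in H^1(\mathbb R^{3p})$ with $f\ge0$ and $\|f\|_2=1$. Define

$$\mathcal E_p(w,f)=\int\sum_jw(y_j)f^2\,dy-\|\nabla f\|_2^2-\frac{\|\nabla w\|_2^2}{24\chi},\qquad e_p=36\chi^2p^3\mathcal P_3 .$$

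Let $\mu(w)=\sup\operatorname{Sp}(\Delta+w)$ on $L^2(\mathbb R^3)$.

**Lemma 5.2.** *We have*
$$\mathcal E_p(w,f)\le p\mu(w)-\frac{\|\nabla w\|_2^2}{24\chi}\le e_p .$$
*If $\mathcal E_p(w_k,f_k)\to e_p$, then, after joint translations, $w_k\to V$ in $L^6$ and $f_k\to\varphi^{\otimes p}$ in $L^2$.*

*Proof.* The first inequality is clear. For normalized $h\in H^1(\mathbb R^3)$, put $V_h=12\chi p(-\Delta)^{-1}h^2$. Completing the square gives

$$\begin{aligned}&p\Big[\int wh^2-\|\nabla h\|_2^2\Big]-\frac{\|\nabla w\|_2^2}{24\chi}\\&\qquad=p\Big[6\chi p\|(-\Delta)^{-1/2}h^2\|_2^2-\|\nabla h\|_2^2\Big]-\frac{\|\nabla(w-V_h)\|_2^2}{24\chi}.\end{aligned}$$

This proves the second inequality.

Now choose $h_k\ge0$ nearly optimal for $\mu(w_k)$. Then $(h_k)$ is a maximizing sequence for (1.4), and $\|\nabla(w_k-V_{h_k})\|_2\to0$. Maximizing sequences for (1.4) are relatively compact in $H^1$ up to translations (Lions [16]), and the positive maximizer is unique up to translations [13]. After translations, therefore, $h_k\to\varphi$ in $H^1$ and $\|\nabla(w_k-V)\|_2\to0$.

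The sequence $(f_k)$ is bounded in $H^1$, so it is maximizing for the quadratic form of $\sum_j(\Delta_j+V(y_j))$. By the Euler–Lagrange equation, $\varphi>0$ is an eigenfunction of $\Delta+V$ with a positive eigenvalue. Since $V$ vanishes at infinity, this eigenvalue is the simple isolated top of the spectrum. Hence $f_k\to\varphi^{\otimes p}$. ∎

### 5.3 Proof of Theorem 1.3(i)

We write $\Phi$ also for $\Phi\circ\Psi_\kappa$, and put $\Phi_*=E\Phi(\Psi_*)$. Suppose that the claim fails. After an affine change of $\Phi$, we may assume that $0\le\Phi\le1$, and that $\langle\Phi\rangle\ge\Phi_*+4\varepsilon$ along a sequence $\kappa\to\infty$, for some $\varepsilon>0$. Lemma 4.1(b) with $\theta=\kappa^{-2}$ then provides states with deficiency at most $\kappa^{-2}$ and with $\langle\Phi\rangle_F\ge\Phi_*+3\varepsilon$.

**1. Localization.** Fix a large $\ell$ and a countable dense family $(g_k)$ in $C_c^\infty(\mathbb R^3)$. We apply Lemma 2.2 twice.

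The first partition confines each $x_j$ to a cube of side $\ell\kappa$, with center $z_j$. Its error is $C/(\ell^2\kappa)$.

The second partition confines each of the numbers $w^\kappa_\eta(g_k(\cdot-z_j/\kappa))$, with $k\le m$ and $j\le p$, to an interval of length $1/m$. Each such number changes by $O(\kappa^{-3})$ under the exchange across each of $O(\kappa^3)$ bonds, and is unaffected by the other jumps. So the error is at most $C_m\kappa^{-3}$. We let $m\to\infty$ so slowly with $\kappa$ that this is $o(1/\kappa)$.

All pieces have nonnegative deficiency. The pieces that satisfy $\langle\Phi\rangle_F\ge\Phi_*+\varepsilon$ after normalization have total squared norm at least $2\varepsilon$. So one of them, called $F$ from now on, has deficiency at most $C/(\varepsilon\ell^2\kappa)+o(1/\kappa)$. By (1.3),

$$\liminf_{\kappa\to\infty}\kappa\,\mathcal E(F)\ge\tfrac16p\chi G(0)+e_p-\frac C{\varepsilon\ell^2}. \tag{5.6}$$

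In particular, (5.5) applies when $\ell$ is large.

**2. Passage to the limit.** Along a subsequence, each $(z_i-z_j)/\kappa$ converges or tends to infinity. This divides $\{1,\dots,p\}$ into clusters. For each cluster $\mathfrak c$, let $z_{\mathfrak c}$ be one of its centers. Put $y_j=(x_j-z_{\mathfrak c})/\kappa$ for $j\in\mathfrak c$. Along a further subsequence, the law of $y=(y_1,\dots,y_p)$ converges to a compactly supported probability measure $\pi$.

By (5.1) and (5.5), the second moment of $w^\kappa_\eta(g(\cdot-z_{\mathfrak c}/\kappa))$ is at most $C\|g\|_\infty^2$ for all $g$ supported in a fixed ball. Expanding in Fourier series shows that the fields $w^\kappa_\eta(z_{\mathfrak c}/\kappa+\cdot)$ are bounded in mean square in $H^{-7/4}_{\rm loc}$. Hence they are tight in $\mathcal H$.

Because of the second partition, every limit point is deterministic. So we may assume that these fields converge in probability to some $w_{\mathfrak c}$. The first bound in (5.1) gives $|w_{\mathfrak c}(g)|\le C\|g\|_{6/5}$, that is, $w_{\mathfrak c}\in L^6$.

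**3. Energy of the catalyst.** Since $\nabla_b\eta$ is odd under $\Pi_b$, the Cauchy–Schwarz inequality and (5.2) give, uniformly in $b$,

$$\langle\nabla_b\eta\rangle_F^2\le\|\Pi_bF-F\|^2\,\langle(\nabla_b\eta)^2\rangle_F=(2\chi+o(1))\,\|\Pi_bF-F\|^2 .$$

The rescaled mean profile $\kappa\langle\bar\eta(z_{\mathfrak c}+\kappa\,\cdot)\rangle_F$ converges to $w_{\mathfrak c}$ in the sense of distributions. Different clusters move infinitely far apart on scale $\kappa$. By lower semicontinuity of the Dirichlet integral,

$$\liminf_{\kappa\to\infty}\kappa\mathcal D\ge\sum_{\mathfrak c}\frac{\|\nabla w_{\mathfrak c}\|_2^2}{24\chi}. \tag{5.7}$$

**4. Energy of the reactant.** We use (5.3) with $T_0$ fixed and $T=6\theta\kappa^2$, where $\theta$ is small. By (5.4) and (5.5), the middle term contributes at most $C(T_0^{-1/4}+\theta^{1/4})$ to $\kappa\mathcal E(F)$.

For the last term, approximate $p_T$ in $\ell^{6/5}$ by rescaled test functions, using the local limit theorem, and control the error by (5.1). This gives

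$$\kappa\langle p_T*\bar\eta\,(x_j)\rangle_F\longrightarrow\int(e^{\theta\Delta}w_{\mathfrak c})(y_j)\,\pi(dy),\qquad j\in\mathfrak c .$$

The first term of (5.3) is combined with the kinetic energy. For every real $\beta$, with $F'$ the value of $F$ after the step,

$$\kappa(\nabla_{j,i}F)^2\ge\beta\,\nabla_{j,i}(F^2)-\frac{\beta^2}{2\kappa}(F^2+F'^2).$$

Choose $\beta=\nabla_i\psi_{T_0}(x_j)+\mathbf v_{j,i}(y)$, where $\mathbf v\in C_c^\infty(\mathbb R^{3p};\mathbb R^{3p})$. Integrate, and sum over $j$ and $i$. The term linear in $\beta$ gives

$$\sum_j\langle-\Delta\psi_{T_0}(x_j)\rangle_F-\kappa^{-1}\int\operatorname{div}\mathbf v\,d\pi+o(1/\kappa).$$

The function $\nabla_i\psi_{T_0}$ is a uniform limit of local functions. So (5.2) allows us to replace $\beta^2$ by its $\nu$-average, with an error $o(1)$. Under $\nu$, $\nabla_i\psi_{T_0}$ has mean zero. With $G_{T_0}=\frac16\int_0^{T_0}p_\sigma\,d\sigma$, we also have

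$$\sum_i\int(\nabla_i\psi_{T_0})^2d\nu=\chi\,(G_{T_0},\delta_0-p_{T_0})\le\tfrac16\chi G(0).$$

Therefore

$$\limsup_{\kappa\to\infty}\kappa\Big[\sum_j\langle-\Delta\psi_{T_0}(x_j)\rangle_F-\kappa\mathcal K\Big]\le\tfrac16p\chi G(0)+\int\big(\operatorname{div}\mathbf v+|\mathbf v|^2\big)\,d\pi .$$

By (5.6), the last integral is bounded from below uniformly in $\mathbf v$. The usual dual formula for the Fisher information then shows that $\pi=f^2dy$ with $f\in H^1$, and that the infimum over $\mathbf v$ equals $-\|\nabla f\|_2^2$.

**5. Conclusion.** Insert these bounds into (5.6), and let $T_0\to\infty$ and $\theta\downarrow0$. The terms $\frac16p\chi G(0)$ cancel, and we obtain

$$\sum_{\mathfrak c}\Big[\int\sum_{j\in\mathfrak c}\big(w_{\mathfrak c}(y_j)f^2-|\nabla_jf|^2\big)\,dy-\frac{\|\nabla w_{\mathfrak c}\|_2^2}{24\chi}\Big]\ge e_p-\frac C{\varepsilon\ell^2}.$$

By Lemma 5.2, the left-hand side is at most $\sum_{\mathfrak c}e_{|\mathfrak c|}$. Since $e_k$ is proportional to $k^3$, there is only one cluster when $\ell$ is large.

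We have thus found, for each large $\ell$, a pair $(w,f)$ with $\mathcal E_p(w,f)\ge e_p-C/(\varepsilon\ell^2)$. By the continuous mapping theorem, it satisfies

$$\int\Phi\big(w(y_1+\cdot),(y_j-y_1)_{j\ge2}\big)f^2(y)\,dy=\lim_{\kappa\to\infty}\langle\Phi\rangle_F\ge\Phi_*+\varepsilon .$$

The integral is invariant under joint translations of $w$ and $f$. By Lemma 5.2 it tends to $\Phi_*$ as $\ell\to\infty$. This is a contradiction. ∎

### 5.4 Proof of Theorem 1.3(ii)

The function $V$ is radial, strictly decreasing, and vanishes at infinity. So $y\mapsto V(y+\cdot)$ is a homeomorphism onto a closed subset of $\mathcal H\setminus\{0\}$. By Tietze's theorem, there is a continuous map $o\colon\mathcal H\setminus\{0\}\to\mathbb R^3$ with $o(V(y+\cdot))=-y$. For $j=1,2$, put

$$\zeta^j=X^j_s/\kappa+o\big(w^\kappa_{\xi_s}(X^j_s/\kappa+\cdot)\big).$$

By part (i), $\zeta^1-\zeta^2\to0$ in probability. Given $s$ and $\xi$, the variables $\zeta^1$ and $\zeta^2$ are i.i.d. So their coordinatewise conditional median $\zeta_s$ satisfies $\zeta^1-\zeta_s\to0$ in probability. Using part (i) once more,

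$$\big(w^\kappa_{\xi_s}(\zeta_s+\cdot),\ X^1_s/\kappa-\zeta_s,\ X^2_s/\kappa-\zeta_s\big)\longrightarrow(V,Y_1,Y_2)\quad\text{in law}.$$

Let $h$ be bounded and continuous. By conditional independence, the first two moments of $\int h\,d\mu_s$ converge to $\int h\varphi^2$ and to its square. Hence $\int h\,d\mu_s\to\int h\varphi^2$ in probability. ∎
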